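\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Xc}{\check{\mathbb X}^\circ}
\newcommand{\Xt}{\widetilde{\mathbb X}}
\newcommand{\YY}{\mathbb Y}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\MM}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sv}{\mathsf v}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\Weq}{W^{\mathrm{eq}}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Alt}{\operatorname{Alt}}
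\newcommand{\res}{\operatorname{res}}
\newcommand{\co}{\operatorname{co}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Jac}{\mathrm{Jac}}

\begin{document}

\title[Mirror symmetry for Fano quiver moduli]{Gauss--Manin systems and mirror symmetry\\ for Fano quiver moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any Fano manifold which is a fine moduli space of representations of an acyclic quiver. We construct an explicit smooth Landau--Ginzburg model of the same dimension as $X$. We prove that its whole Brieskorn lattice, with the Gauss--Manin connection, is isomorphic to the torus-equivariant small Dubrovin connection of $X$. The mirror carries Pl\"ucker coordinates, which we match with Schur functions of the tautological bundles. For the Kronecker quiver with dimension vector $(1,k)$ we recover the mirror and the main theorem of Marsh and Rietsch for Grassmannians, with a new proof.
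\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mirror symmetry predicts that the Dubrovin connection of a Fano manifold $X$ is the Gauss--Manin system of a function $W_q$ on a variety of the same dimension, equipped with a volume form $\omega$. For a Grassmannian, Marsh and Rietsch \cite[Theorems 4.1 and 5.5]{MR} proved that sending the Schubert class $\sigma^\lambda$ to $[p_\lambda\omega]$, where $p_\lambda$ is a Pl\"ucker coordinate on the mirror, embeds the first connection in the second. Lam and Templier \cite{LT} showed that the embedding is onto, and treated all minuscule flag varieties. Chow \cite{Ch} proved that the two connections are isomorphic for every $G/P$, and this has been unfolded to big quantum cohomology \cite{HLYZZ}. For toric varieties see \cite{Ir}.

A Grassmannian is also a moduli space of quiver representations. In this paper we extend the theorem of Marsh and Rietsch to all fine moduli spaces of acyclic quivers which are Fano. This class \cite{FRS} contains the type $A$ flag varieties, the Fano quiver flag varieties, the Kronecker moduli spaces, and quotients such as $(\mathbb P^1)^{2r+1}/\!/PGL_2$. In general its members are neither toric nor homogeneous.

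Here is an example. Let $X$ be the moduli space of stable triples of linear maps $\C^2\to\C^3$, a Fano sixfold with cohomology of rank $13$. For $a=1,2,3$ take $g_a\in GL_3$ with bottom left entry $1$, and let $h_a\in GL_2$ be the Schur complement of that entry. Take also upper unitriangular $2\times2$ matrices $u_a,u'_a$. Impose
\[
g_1g_2g_3=q^2,\qquad (u_3h_3u'_3)(u_2h_2u'_2)(u_1h_1u'_1)=-q^3 .
\]
A unipotent group of dimension $12$ acts freely on the solutions. The quotient is a smooth sixfold, and the function
\[
W_q=\sum_{a=1}^3\big((g_a)_{21}+(g_a)_{32}-(u_a)_{12}-(u'_a)_{12}\big)
\]
descends to it. Theorem~\ref{t:main} says that the Gauss--Manin system of $W_q$ is the Dubrovin connection of $X$.

Two kinds of mirror have been proposed for such varieties. The first, going back to Hori and Vafa \cite{HV}, uses the mirror of the abelian quotient. This has larger dimension than $X$, and a Weyl group has to be taken into account. Gu and Kalashnikov \cite{GK} verified a version of it for quiver flag varieties at the level of rings. The second kind consists of Laurent polynomials, such as Kalashnikov's candidates for $Y$-shaped quivers \cite{Ka}, which are designed to reproduce the quantum period. Already for Grassmannians a torus can miss critical points \cite{CK}, so it need not see the whole connection. Our model has the dimension of $X$ and gives the whole connection, for every value of the quantum parameters. No semisimplicity is needed; it fails for some Kronecker moduli spaces \cite{BGL}.

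The construction borrows several ideas. We attach to each arrow a variety with a two-sided unipotent action and multiply these varieties, as Berenstein and Kazhdan do with decorated unipotent bicrystals \cite{BK}. The variety of an arrow is modelled on the formula for Rankin--Selberg gamma factors in terms of Bessel functions; see \cite{SZ}. The quotient resembles the configuration spaces with potential of Goncharov and Shen \cite{GS}. That gauging is mirror to such a Whittaker reduction is an idea of Teleman \cite{Te}. In the proof we turn bi-Whittaker $D$-modules into difference modules, as in \cite{BF,Gi}. Chow's proof for $G/P$ also rests on \cite{BF}. We derive what we need for $GL_d$ directly, using the operators of Arakawa and Suzuki \cite{AS}. The Gromov--Witten input is the quasimap theory of \cite{CFK,We,Zh}.

The paper is arranged as follows. Sections~\ref{s:A} and~\ref{s:B} introduce the two models, and Section~\ref{s:main} states the results. Section~\ref{s:geom} shows that the mirror is smooth and finds its critical points. The proof of the main theorem is outlined in Section~\ref{s:outline} and completed in Section~\ref{s:end}.

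\section{The $A$-model}\label{s:A}

\subsection{Fano quiver moduli}
Fix a connected quiver without oriented cycles. It has vertex set $I$ and arrows $a=1,\dots,n$, where $n\ge1$ and $a$ goes from $s(a)$ to $t(a)$. Fix positive integers $\mathbf d=(d_i)_{i\in I}$ with no common factor, and put
\[
\Rep=\bigoplus_a\operatorname{Hom}(\C^{d_{s(a)}},\C^{d_{t(a)}}),\qquad G=\prod_iGL_{d_i},\qquad
\theta_i=\sum_{t(a)=i}d_{s(a)}-\sum_{s(a)=i}d_{t(a)} .
\]
A representation is semistable if $\sum\theta_i\dim E_i\ge0$ for every subrepresentation $E$. It is stable if the inequality is strict for proper nonzero $E$. We assume throughout:
\begin{equation}\label{e:A}
\text{the stable locus $\Rep^s$ is nonempty and equals the semistable locus.}
\end{equation}
Then $\Rep^s$ is a torsor under $PG=G/\C^*$ over a projective manifold $X$ of dimension $N=\dim\Rep-\dim G+1$ \cite{Ki}. Since $\theta$ is the character $\det\Rep$, this manifold is Fano. The special choice of stability parameter loses nothing.

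\begin{prop}\label{p:reduce}
Consider an acyclic quiver, an indivisible dimension vector, and any stability parameter for which semistability implies stability. If the moduli space $X$ is Fano of positive dimension, then it also arises from a quiver and a dimension vector satisfying \eqref{e:A}.
\end{prop}

\begin{proof}
We use only that $X$ is the base of a $PG$-torsor $\Rep^\circ$ which is open in $\Rep$, and we pass to perpendicular categories as in \cite{Sc,Fe}.

Suppose that the complement of $\Rep^\circ$ contains a divisor $\{f=0\}$ with $f$ irreducible. As $X$ is projective, $f$ spans the semi-invariants of its weight. Semi-invariants are spanned by the determinants $c^E$, where $c^E(M)\neq0$ exactly when $\operatorname{Hom}(E,M)=\operatorname{Ext}^1(E,M)=0$ \cite{DW1}. Choose $E$ of least dimension with $c^E$ a nonzero multiple of $f$. Since $c^E$ is multiplicative in exact sequences, $E$ is stable for the weight given by the Euler pairing with $\mathbf d$.

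By reciprocity \cite{DW1}, the space of semi-invariants of this weight for the dimension vector of $E$ is one-dimensional. By the generalised Fulton conjecture \cite{DW2}, so are the spaces for all its positive multiples. Hence the moduli space containing $E$ is a point, and $\operatorname{Ext}^1(E,E)=0$. By \cite{Sc} the perpendicular category of $E$ is the representation category of an acyclic quiver with one vertex less, and $\{f\ne0\}\cong G\times_{G_1}\Rep_1$ for the corresponding group and representation space. So $X$ arises in the same way from the smaller quiver. The new dimension vector is indivisible, because $\mathbf d$ depends on it $\Z$-linearly. We discard vertices of dimension zero; the remaining quiver is connected because $PG_1$ has free orbits.

By induction we may assume that the complement of $\Rep^\circ$ has codimension at least two. The anticanonical ring of $X$ is then the ring of semi-invariants of weights $r\theta$, $r\geq0$. Hence $\Rep^\circ$ lies in the $\theta$-semistable locus, whose quotient is $X$. This inclusion is an affine morphism, since $\Rep^\circ\to X$ is affine. Its complement is therefore a divisor or empty, so it is empty.
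\end{proof}

\subsection{The Dubrovin connection}
The torus $\mathbb T=(\C^*)^n$ acts on $X$ by scaling the arrows, with equivariant parameters $x=(x_a)$. Introduce Chern roots $\sigma_{i,b}$, $1\le b\le d_i$, and put
\[
\mathfrak S=\prod_i\mathfrak S_{d_i},\qquad Z=\C[\sigma]^{\mathfrak S},\qquad Q_i(u)=\prod_b(u-\sigma_{i,b}).
\]
The \emph{weights} of the arrow $a$ are the linear forms $w=\sigma_{t(a),b}-\sigma_{s(a),c}+x_a$. A prime on a space of functions of $\sigma$ denotes the subspace invariant under adding one constant to all the $\sigma_{i,b}$. Characteristic classes of the torsor give a map $\kappa:Z'[x]\to H^*_{\mathbb T}(X)$.

The quantum parameters lie in the torus $\QQ=\{q\in(\C^*)^I:\prod q_i^{d_i}=1\}$, whose cocharacters are the characters of $PG$. Thus a curve class $\beta$ defines a monomial $q^\beta$. Put
\[
\bar q_i=(-1)^{d_i-1}q_i,\qquad \RR=\OO(\QQ)[x,z],\qquad H_{A,0}=H^*_{\mathbb T}(X)\otimes_{\C[x]}\RR .
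\]
We give $q_i$ degree $\theta_i$, and we give $x_a$, $z$, $\sigma_{i,b}$ degree $1$. For $\eta\in\Z^I$ with $\sum\eta_id_i=0$ let $\partial_\eta=\sum\eta_iq_i\partial_{q_i}$ and $\sigma_\eta=\sum_{i,b}\eta_i\sigma_{i,b}$. The Dubrovin connection on $H_{A,0}[z^{-1}]$ is
\[
{}^A\nabla_\eta=\partial_\eta+z^{-1}\kappa(\sigma_\eta)\star,\qquad
{}^A\nabla_{\mathcal E}=\mathcal E+\mathbf{gr}-z^{-1}c_1^{\mathbb T}(X)\star .
\]
Here $\star$ is the small quantum product, $\mathcal E=z\partial_z+\sum x_a\partial_{x_a}$, and $\mathbf{gr}$ multiplies the elements of a homogeneous basis by their degrees. Since $c_1^{\mathbb T}(X)$ is the sum of the weights,
\begin{equation}\label{e:euler}
\nabla_{\mathcal E}=\deg-\nabla_\theta-z^{-1}\sum_ad_{s(a)}d_{t(a)}x_a .
\end{equation}
For dual bases $\phi_j,\phi^j$ let
\[
\mathsf S(\alpha)=\alpha+\sum_{\beta\ne0}\sum_jq^\beta\Big\langle\frac{\phi^j}{z-\psi},\alpha\Big\rangle_{0,2,\beta}\phi_j .
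\]
This operator satisfies $(z\partial_\eta+\kappa(\sigma_\eta))\circ\mathsf S=\mathsf S\circ z\,{}^A\nabla_\eta$ and $\mathsf S(-z)^*=\mathsf S(z)^{-1}$.

\subsection{Quantum tautological classes}
Let $\widehat\Gamma$ be the space of fractions $p/\prod_w\prod_{j=1}^r(w+jz)$ with $p\in\C[\sigma,x,z]$ and $r\ge0$. Let $\Gamma=\widehat\Gamma^{\mathfrak S}$. We have a map
\[
\Pi:\widehat\Gamma\to\Gamma,\qquad \Pi(F)=\Delta^{-1}\sum_{\tau\in\mathfrak S}\operatorname{sgn}(\tau)\,\tau F,\qquad \Delta=\prod_i\det(\sigma_{i,b}^{\,r-1})_{b,r}.
\]
Put $[w]_r=w(w-z)\cdots(w-(r-1)z)$ and $[w]_{-r}=1/((w+z)\cdots(w+rz))$ for $r\ge0$. The lattice $\prod\Z^{d_i}$ acts on $\widehat\Gamma$ by
\begin{equation}\label{e:shift}
T^\nu F=F(\sigma-z\nu)\prod_w[w]_{\langle w,\nu\rangle}.
\end{equation}
This operator and the monomial $\bar q^\nu=\prod_{i,b}\bar q_i^{\,\nu_{i,b}}$ both have degree $\theta(\nu)=\sum_w\langle w,\nu\rangle$. As the quiver is acyclic, there is an $\mathfrak S$-invariant $\nu_0$ with all $\langle w,\nu_0\rangle>0$. For every $F\in\widehat\Gamma$,
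\begin{equation}\label{e:clear}
T^{r\nu_0}F\text{ is a polynomial for }r\gg0 .
\end{equation}

For $F\in\widehat\Gamma'$ put $\mathcal I(F)=\sum_\nu\bar q^\nu T^{-\nu}F$, where $\nu$ is taken modulo constant vectors. We expand in $z^{-1}$ and take the coefficients in the equivariant cohomology of the complete flag bundle of the torsor over $X$. Multiplication by $\Delta$ embeds $H^*_{\mathbb T}(X)$ in this ring.

If $F$ is a polynomial, the term $\nu$ is divisible by $\prod_{\langle w,\nu\rangle<0}w$. This is the class of the subspace of $\Rep$ on which $\nu$ has nonnegative weights, so it vanishes unless that subspace contains a stable point. The remaining $\nu$ lie in finitely many closed cones on which $\theta$ is positive away from $0$. Hence only finitely many terms occur for each value of $\theta(\nu)$. By \eqref{e:clear} the series is defined for all $F$, and
\begin{equation}\label{e:Ishift}
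\mathcal I(T^\nu F)=\bar q^\nu\mathcal I(F).
\end{equation}

\begin{prop}\label{p:quasimap}
There are a Laurent polynomial $c(q)$, homogeneous of degree $1$, and a graded $\C[x,z]$-linear map $\kappa_q:Z'[x,z]\to H_{A,0}$ with $\kappa_q(1)=1$, such that
\begin{equation}\label{e:IS}
\mathcal I(\Delta f)=\Delta\,e^{c(q)/z}\,\mathsf S(\kappa_q(f)).
\end{equation}
The difference $\kappa_q(f)-\kappa(f)$ involves only monomials in $q$ of positive degree.
\end{prop}

\begin{proof}
Let $I_f$ be the quasimap $I$-function of $\Rep/\!/PG$ with the class $f$ inserted at the base point $0\in\mathbb P^1$. Webb's formula \cite[Theorem 1.1.1 and Section 6]{We}, in its equivariant form with insertions, says that $\Delta I_f=\mathcal I(\Delta f)$. Its hypothesis that the maximal torus acts freely on its own semistable locus holds after a small generic perturbation of $\theta$. By \eqref{e:A} this changes neither $\Rep^s$ nor the quasimap spaces. For degree reasons $I_1=1+c(q)/z+O(z^{-2})$, which defines $c$.

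Define $\mathsf S^{0+}$ like $\mathsf S$, using quasimap invariants. Zhou's genus zero wall-crossing theorem \cite[Section 1]{Zh} states, in our situation, that the big $J$-functions satisfy $J^{0+}(t)=J(t+c(q))$. (For the equivariant form, apply it to fibre classes of the GIT quotients $X\times_{\mathbb T}(\C^r\setminus0)^n$ with $r\to\infty$.) Differentiating at $t=0$ and using the string equation gives $\mathsf S^{0+}=e^{c/z}\mathsf S$.

Now consider graph quasimaps with one marking, required to lie over $\infty\in\mathbb P^1$. They have no rational tails, so $0$ is a smooth point of the domain and gives an evaluation map to $[\Rep/PG]$. Let $\kappa_q(f)$ be the generating series of the virtual pushforwards of $\mathrm{ev}_0^*f$ under evaluation at the marking. It is polynomial in $z$ by properness, and it is a finite sum by homogeneity. Localisation for the rotation of $\mathbb P^1$, as in \cite[Theorem 5.4.1]{CFK}, gives $\kappa_q(f)=\mathsf S^{0+}(-z)^*I_f$, the two factors coming from $\infty$ and $0$. This is \eqref{e:IS}. Letting $z\to\infty$ gives $\kappa_q(1)=1$.
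\end{proof}

Note that $c=0$ if the $\theta_i$ have a common factor. Also $\kappa_q(f)=\kappa(f)$ whenever $f\in Z'[x]$ satisfies $\mathcal I(\Delta f)=\Delta f+O(z^{-1})$.

\section{The $B$-model}\label{s:B}

Let $U_r\subset GL_r$ be the upper unitriangular group, $U=\prod U_{d_i}$, $\fu=\operatorname{Lie}U$ and $\ell=\dim U$. On all of these, $\chi$ denotes the sum of the entries just above the diagonal. We write $e_b$ and $e_b^*$ for the standard columns and rows. Let $\cZ$ be the centre of $G$ and let $G'=\{\prod\det g_i=1\}$. We identify $\QQ$ with $\cZ\cap G'$ by $q\mapsto\bar q$.

\subsection{The variety of an arrow}
Fix an arrow $a$ from $s$ to $t$, and let $d\le e$ be the numbers $d_s,d_t$. Let
\[
S=\{g\in GL_e: g_{bc}=\delta_{b,c+d}\text{ for }b\ge c+d\}.
\]
Thus $g=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$, where $B$ is $d\times d$ and $C\in U_{e-d}$. For $(g,u,u')\in S\times U_d\times U_d$ put
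\begin{gather*}
h=B-AC^{-1}D,\qquad g^\flat=-uhu',\qquad
\iota=\begin{pmatrix}u^{-1}\\0\end{pmatrix},\qquad \rho=u\begin{pmatrix}1&-AC^{-1}\end{pmatrix},\\
\mathsf w=\sum_{c=1}^{e-d+1}g_{c+d-1,c}-\chi(u)-\chi(u').
\end{gather*}
Let $Y_a=S\times U_d\times U_d\times\prod_{i\ne s,t}U_{d_i}$, and write $u_i$ for the last components. Set
\[
(g_t,g_s,P_t,P_s,\epsilon)=\begin{cases}(g,g^\flat,\iota,\rho,1)&\text{if }d_t\ge d_s,\\ (g^\flat,g,\rho,\iota,-1)&\text{if }d_t<d_s.\end{cases}
\]
So $P_t:\C^{d_s}\to\C^{d_t}$ and $P_s:\C^{d_t}\to\C^{d_s}$, and both send $e_1$ to $e_1$. Define $\mu_a:Y_a\to G$ and the potential by
\begin{gather*}
\mu_{a,t}=g_t,\qquad \mu_{a,s}=(-1)^{d_t}g_s^{-1},\qquad \mu_{a,i}=u_i\quad(i\ne s,t),\\
W_a=\epsilon\,\mathsf w+\sum_{i\ne s,t}\chi(u_i),\qquad \Weq_a=W_a-x_a\log\det g_t .
\end{gather*}
As $\det g=(-1)^{de}\det g^\flat$, the map $\mu_a$ lands in $G'$. The variety $Y_a$ is open in an affine space. Let $\omega_a$ be the standard volume form divided by $(\det g_t)^{d_t}$.

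A pair $v,v'\in U_e$ acts by $(g,u,u')\mapsto(vgv',u\bar v^{-1},\bar v'^{-1}u')$. Here $\bar v$ is the top left $d\times d$ block of $v$, and $\bar v'$ is the bottom right $d\times d$ block of $v'$. This fixes $g^\flat$ and adds $\chi(v)+\chi(v')$ to $\mathsf w$. A pair $v,v'\in U_d$ acts by $(g,u,u')\mapsto(g,vu,u'v')$, which subtracts $\chi(v)+\chi(v')$. Combining these actions, with an inversion at the vertex $s$, we obtain a two-sided action of $U$ on $Y_a$. It preserves $\omega_a$ and satisfies
\begin{equation}\label{e:equiv}
\begin{gathered}
\mu_a(vyv')=v\mu_a(y)v',\qquad P_t(vyv')=v_tP_t(y)v'_s,\\
W_a(vyv')=W_a(y)+\chi(v)+\chi(v').
\end{gathered}
\end{equation}

\subsection{The mirror LG model}
Let $\YY=Y_1\times\dots\times Y_n$ and $\mu=\mu_1\cdots\mu_n:\YY\to G'$. The group $U^n$ acts by $y_a\mapsto v_ay_av_{a+1}^{-1}$, where $v_{n+1}=v_1$.

\begin{defn}
Put $\Xt=\mu^{-1}(\QQ)$. The mirror of $X$ is $\Xc=\Xt/U^n$, with
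\[
W=\sum_aW_a-c(q),\qquad \Weq=\sum_a\Weq_a-c(q).
\]
We write $(\Xc_q,W_q)$ for the fibre over $q\in\QQ$.
\end{defn}

The following proposition is proved in Section~\ref{s:geom}.

\begin{prop}\label{p:smooth}
The map $\mu:\YY\to G'$ is a submersion along $\Xt$. The quotient $\Xc$ is quasi-projective and smooth over $\QQ$ of relative dimension $N$, and $\Xt\to\Xc$ is a Zariski locally trivial $U^n$-torsor.
\end{prop}

To define the relative volume form $\omega$ on $\Xc$, divide $\omega_1\wedge\dots\wedge\omega_n$ by the pullback of a Haar form $\omega_{G'}$. Then contract with a top polyvector of $\operatorname{Lie}U^n$, and multiply by
\[
q^\varrho:=\prod_iq_i^{d_i(d_i-1)/2}.
\]

Give $g_{bc}$ degree $d+c-b$, and give the $(b,c)$ entries of $u,u',u_i$ degree $c-b$. This defines a $\C^*$-action on $\Xc$ for which $W$ has degree $1$ and $q_i$ has degree $\theta_i$. The form $\omega$ has degree $0$. Indeed, the Haar form of $U_r$ has degree $\binom{r+1}3$, and the standard form on $S$ has degree $de^2+\binom{e-d+1}3$. So $\omega_a$, contracted along one copy of $U$, has degree $d_sd_t(d_s-d_t)/2$. These numbers add up to $-\deg q^\varrho$.

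If all $d_i=1$, then $Y_a=\C^*$ with $W_a$ the coordinate, and we have Givental's mirror of the toric variety $X$.

\subsection{The Gauss--Manin system}
We do not claim that $\Xc$ is affine, so we use hypercohomology.

\begin{defn}
The \emph{Brieskorn lattice} is the graded $\RR$-module
\[
G^W_0=\mathbb H^N\big(\Xc,\ (\Omega^\bullet_{\Xc/\QQ}[x,z],\ zd+d\Weq\wedge)\big),
\]
and the \emph{Gauss--Manin system} is $G^W=G^W_0[z^{-1}]$ with its Gauss--Manin connection ${}^B\nabla$.
\end{defn}

For a global top form $\alpha$, and a lift $\sv$ of $\partial_\eta$ when one exists, we have
\[
{}^B\nabla_\eta[\alpha]=[\mathcal L_\sv\alpha+z^{-1}\sv(\Weq)\alpha],\qquad
{}^B\nabla_{\mathcal E}[\alpha]=[\mathcal E\alpha-z^{-1}W\alpha],
\]
as in \cite{MR}. Lifting $\partial_\theta$ by the $\C^*$-action shows that \eqref{e:euler} also holds for ${}^B\nabla$.

\section{Main results}\label{s:main}

\subsection{Isomorphism of connections}

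\begin{thm}\label{t:main}
For every quiver and dimension vector satisfying \eqref{e:A}, and every numbering of the arrows, there is an isomorphism of graded $\RR$-modules
\[
\Phi:H_{A,0}\longrightarrow G^W_0,\qquad \Phi(1)=[\omega],
\]
which carries ${}^A\nabla_\eta$ and ${}^A\nabla_{\mathcal E}$ to ${}^B\nabla_\eta$ and ${}^B\nabla_{\mathcal E}$. The hypercohomology of the twisted de Rham complex vanishes above degree $N$.
\end{thm}

By Proposition~\ref{p:reduce} this covers every Fano fine moduli space of an acyclic quiver. By the last assertion, $G^W_0$ commutes with specialising $q$, $x$ and $z$. Setting $x=0$ gives the non-equivariant theorem. Setting $x=z=0$ and using Proposition~\ref{p:crit} gives the following.

\begin{cor}
For every $q\in\QQ$ the function $W_q$ has exactly $\dim H^*(X)$ critical points, counted with multiplicity. Its critical values are the eigenvalues of $c_1(X)\star$.
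\end{cor}

\subsection{Pl\"ucker coordinates}
Fix a vertex $i$. For $1\le a\le n+1$ put
\[
\mathbf v_a=(\mu_1\cdots\mu_{a-1})_i\,e_1\in\C^{d_i},\qquad \pi_a(u)=\prod_{a'<a,\ t(a')=i}Q_{s(a')}(u+x_{a'}).
\]
For a set $J=\{a_1<\dots<a_{d_i}\}$ of such indices define
\[
p_{i,J}=\det(\mathbf v_{a_1},\dots,\mathbf v_{a_{d_i}}),\qquad
s_{i,J}=\frac{\det(\pi_{a_r}(\sigma_{i,b}))_{b,r}}{\det(\sigma_{i,b}^{\,r-1})_{b,r}} .
\]
The first is a regular function on $\Xc$. The second is a generalised Schur function in $Z'[x]$.

\begin{thm}\label{t:pluck}
Suppose that no arrow $a<\max J$ starts at $i$. Then
\[
\Phi(\kappa_q(s_{i,J}))=[p_{i,J}\,\omega].
\]
\end{thm}

As the quiver is acyclic, the arrows can be numbered so that at every vertex the incoming arrows precede the outgoing ones.

\subsection{The Grassmannian}
Take $n$ arrows from a vertex $s$ of dimension $1$ to a vertex $t$ of dimension $k<n$. Then $X=Gr_{n-k}(\C^n)$, $q=q_t$ and $c=0$.

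\begin{cor}\label{c:MR}
In this case $(\Xc_q,W_q,\omega)$ is the model of \cite{MR}, up to a constant factor in $\omega$, and $\Phi(\sigma^\lambda_{\mathbb T})=[p_\lambda\omega]$ for all $\lambda$.
\end{cor}

Thus Theorems~\ref{t:main} and~\ref{t:pluck} contain Theorems 4.1 and 5.5 and Conjecture 3.4 of \cite{MR}.

\begin{proof}
Here $Y_a$ consists of the invertible upper Hessenberg matrices $g_a$ with subdiagonal entries $1$, and $W_a=\tr g_a$. Read indices modulo $n$. The matrix $v_a$ with columns $e_1,\ g_ae_1,\ g_ag_{a+1}e_1,\dots$ is unitriangular, and $v_a^{-1}g_av_{a+1}$ is a companion matrix. So tuples of companion matrices form a slice for $U^n$. The change of variables to this slice extends to an isomorphism of affine spaces, so it has constant Jacobian.

On the slice, $g_1\cdots g_{a-1}$ has columns $\mathbf v_a,\dots,\mathbf v_{a+k-1}$, and $\mu=\bar q$ says that $\mathbf v_{a+n}=(-1)^{k-1}q\mathbf v_a$. Hence $(\mathbf v_1,\dots,\mathbf v_n)$ identifies $\Xc_q$ with the open subset of $Gr_k(n)$ where the cyclically consecutive minors do not vanish. The trace of $g_a$ is the coefficient of $\mathbf v_{a+k-1}$ in $\mathbf v_{a+k}$. Therefore
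\[
W_q=\sum_{a=1}^n\frac{\det(\mathbf v_a,\dots,\mathbf v_{a+k-2},\mathbf v_{a+k})}{\det(\mathbf v_a,\dots,\mathbf v_{a+k-1})},
\]
which is \cite[Definition 6.1]{MR}. Each $\det g_a$ is a ratio of two consecutive denominators. It follows that the equivariant potential of \cite{MR} is $\Weq+(\sum x_a)\log q$. This matches their linearisation of $\mathcal O(1)$, which differs from ours by $\sum x_a$.

The standard form on the last column of $g_a$ is $d^k\mathbf v_{a+k}/\det(\mathbf v_a,\dots,\mathbf v_{a+k-1})$. Hence $\omega$ is a constant times $\bigwedge_{a=k+1}^nd^k\mathbf v_a$, divided by the $n$ cyclic minors. This is the form of \cite{MR}.

Finally, the $\tau_b=\sigma_{t,b}-\sigma_{s,1}$ are the Chern roots of the quotient bundle. For $J=J_\lambda\subset[1,n]$, the factorial Schur function $s_{t,J}$ represents $\sigma^\lambda_{\mathbb T}$ by the formula of \cite{KL}. We have
\[
\mathcal I(\Delta s_{t,J})=\sum_{\nu\in\Z_{\ge0}^k}\bar q^\nu\,
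\frac{\det(\pi_{a_r}(\tau_b+\nu_bz))}{\prod_{a,b}\prod_{j=1}^{\nu_b}(\tau_b+x_a+jz)},
\]
where we have set $\sigma_{s,1}=0$. As $\deg\pi_{a_r}<n$, the terms with $\nu\ne0$ are $O(z^{-1})$. So $\kappa_q(s_{t,J})=\sigma^\lambda_{\mathbb T}$, and Theorem~\ref{t:pluck} applies.
\end{proof}

\begin{rem}
We do not determine the hypercohomology below degree $N$, which is not part of the Gauss--Manin system. We make no claim about quiver moduli spaces which are singular or not Fano.
\end{rem}

\section{The geometry of the mirror}\label{s:geom}

\subsection{Two families of vector fields}
The next lemma is used three times: for smoothness, for the critical points, and for the relations in the Gauss--Manin system.

\begin{lem}\label{l:vf}
Let $a$ go from $s$ to $t$, let $\{i,j\}=\{s,t\}$, and put $\epsilon_t=1$, $\epsilon_s=-1$. For each constant matrix $H:\C^{d_i}\to\C^{d_j}$ there is a vector field $\sv$ on $Y_a$, moving only $g$, such that
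\begin{gather*}
\sv(g_i)=P_iHg_i,\qquad \sv(g_j)=HP_ig_j,\qquad \sv(W_a)=\epsilon_i(Hg_i)_{d_j,1},\\
\mathcal L_\sv\omega_a=(d_i-d_t)\tr(HP_i)\,\omega_a .
\end{gather*}
\end{lem}

\begin{proof}
If $g_i=g$, put $\sv(g)=\iota Hg$. This moves only the first $d$ rows, so it is tangent to $S$. Writing $H=(H_1,H_2)$ we find $\sv(h)=u^{-1}H_1h$, and hence $\sv(g^\flat)=H\iota g^\flat$. The only term of $\mathsf w$ which moves is $g_{d1}$, so $\sv(\mathsf w)=(Hg)_{d1}$.

If $g_i=g^\flat$, put $\sv(g)=H\rho g$. Since $\rho g=(0,\ uh)$, this moves only the last $d$ columns. So it is tangent to $S$ and fixes $\rho$. We find $u\,\sv(h)=\rho Huh$, and hence $\sv(g^\flat)=\rho Hg^\flat$. Only the term $g_{e,e-d+1}$ of $\mathsf w$ moves, so $\sv(\mathsf w)=(Huh)_{e1}=-(Hg^\flat)_{e1}$.

In both cases $d_i$ columns move, each by an affine vector field of divergence $\tr(HP_i)$. Also $\sv(\log\det g_t)=\tr(HP_i)$. This gives the last formula.
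\end{proof}

\subsection{Smoothness}
Put $\gamma_a=\mu_1\cdots\mu_a$ and $\gamma_0=1$. To $y\in\YY$ we attach the representation
\[
\phi(y)_a=\gamma_{a-1,t(a)}\,P_t(y_a)\,\gamma_{a,s(a)}^{-1}.
\]
By \eqref{e:equiv}, the group $U^n$ acts on $\phi(y)$ through $v_1\in G$.

\begin{lem}\label{l:ss}
If $y\in\Xt$, then $\phi(y)$ is semistable, and hence stable.
\end{lem}

\begin{proof}
For a subspace $E\subset\C^r$, let $\delta(E)$ be the sum of the indices $b$ at which $E\cap\langle e_1,\dots,e_b\rangle$ jumps. It is $U_r$-invariant, and
\begin{equation}\label{e:delta}
0\le\delta(E')-\delta(E)\le r\dim(E'/E)\qquad\text{for }E\subset E'.
\end{equation}

First consider one arrow. For $M\subset\C^e$ and $E\subset\C^d$ put
\[
\zeta(M)=\delta(M)-\delta(g^{-1}M)-d\dim M,\qquad
\zeta(E)=\delta(E)-\delta((g^\flat)^{-1}E)-e\dim E.
\]
We claim that subspaces $M_s\subset\C^{d_s}$ and $M_t\subset\C^{d_t}$ with $P_tM_s\subset M_t$ satisfy $\zeta(M_t)\le\zeta(M_s)$.

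Using the action of $U\times U$ we may assume that $g=\left(\begin{smallmatrix}0&h\\1&0\end{smallmatrix}\right)$ and $u=u'=1$. Then $\iota$ and $\rho$ are the inclusion and projection for $\C^e=\C^d\oplus\C^{e-d}$. Given $M\subset \C^e$, let $E_0\subset E_1$ be its intersection with $\C^d$ and its projection to $\C^d$. Define $K_0\subset K_1\subset\C^{e-d}$ in the same way. Both inclusions have the same codimension $r$, and
\begin{align*}
\delta(M)&=\delta(E_0)+\delta(K_1)+d\dim K_1,\\
\delta(g^{-1}M)&=\delta(K_0)+\delta(h^{-1}E_1)+(e-d)\dim E_1 .
\end{align*}
By \eqref{e:delta} it follows that
\begin{align*}
\zeta(M)-\zeta(E_0)&=\big(\delta(K_1)-\delta(K_0)-(e-d)r\big)-\big(\delta(h^{-1}E_1)-\delta(h^{-1}E_0)\big)\le0,\\
\zeta(M)-\zeta(E_1)&=\big(\delta(K_1)-\delta(K_0)\big)+\big(dr-\delta(E_1)+\delta(E_0)\big)\ge0 .
\end{align*}
Also $\zeta$ reverses inclusions of subspaces of $\C^d$, again by \eqref{e:delta}. If $P_t=\iota$, take $M=M_t$, so that $M_s\subset E_0$. If $P_t=\rho$, take $M=M_s$, so that $E_1\subset M_t$. The claim follows in both cases.

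Now let $E$ be a subrepresentation of $\phi(y)$, and put $\delta_a=\sum_i\delta(\gamma_{a,i}^{-1}E_i)$. Apply the claim to the arrow $a$, with $M_t=\gamma_{a-1,t}^{-1}E_t$ and $M_s=\gamma_{a,s}^{-1}E_s$. We get
\[
\delta_{a-1}-\delta_a\le d_{s(a)}\dim E_{t(a)}-d_{t(a)}\dim E_{s(a)} .
\]
Since $\gamma_n$ is central, $\delta_n=\delta_0$. Summing over $a$ gives $\sum\theta_i\dim E_i\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:smooth}]
Suppose that $\xi\in\fg=\operatorname{Lie}G$ satisfies $\tr(\xi\,d\mu\,\mu^{-1})=0$ at $y\in\Xt$. Pairing with the vector fields of Lemma~\ref{l:vf} for $i=t$ gives $\xi_{t(a)}\phi_a=\phi_a\xi_{s(a)}$ for all $a$. A stable representation has only scalar endomorphisms, so $\xi$ is scalar. Hence $\mu$ is a submersion to $G'$ at $y$.

The variety $\Rep^s\times G^{n-1}$ is a $U^n$-torsor over $(\Rep^s\times(G/U)^n)/G$. This base is a quasi-projective fibre bundle over $X$, with fibre $(G/U)^n/\C^*$. The map $(\phi,\gamma_1,\dots,\gamma_{n-1})$ from $\Xt$ to the torsor is equivariant and affine, so it descends. This constructs $\Xc$. Torsors under unipotent groups are Zariski locally trivial. Finally $\dim Y_a=d_{s(a)}d_{t(a)}+\ell$, which gives the relative dimension.
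\end{proof}

\subsection{Critical points}
Let $\Jac$ be the ring of functions on the zero scheme of $d\Weq$ in $\Xc\times\C^n_x$, the differential being taken along the fibres $\Xc_q$. Put
\[
\lambda_i(u)=\prod_{t(a)=i}Q_{s(a)}(u+x_a)\Big/\prod_{s(a)=i}(-1)^{d_{t(a)}}Q_{t(a)}(u-x_a).
\]

\begin{prop}\label{p:crit}
The zero scheme is affine. The ring $\Jac$ is the quotient of $Z'[x][(\prod w)^{-1}]\otimes\OO(\QQ)$ by the equations
\begin{equation}\label{e:bethe}
\lambda_i(u)\equiv\bar q_i\pmod{Q_i(u)},\qquad i\in I.
\end{equation}
Here $Q_i$ is the characteristic polynomial of $\xi_i$, where $\xi\in\operatorname{Lie}G'$ is the Lagrange multiplier defined by $\sum d\Weq_a=\tr(\xi\,d\mu\,\mu^{-1})$.
\end{prop}

\begin{proof}
First consider one arrow, and let $\Lambda\subset Y_a\times\fg\times\C_{x_a}$ be the scheme defined by $d\Weq_a=\tr(\xi\,d\mu_a\,\mu_a^{-1})$. Put $\xi'=\mu_a^{-1}\xi\mu_a$. By \eqref{e:equiv}, all $\xi_i$ and $\xi'_i$ are upper Hessenberg with subdiagonal entries $1$. Such a matrix is conjugate to a companion matrix by a unique unitriangular matrix. So $\Lambda=U\times U\times\Lambda_0$, where on $\Lambda_0$ all $\xi_i,\xi'_i$ are companion matrices. On $\Lambda_0$ we have $\xi=\xi'$, so $\mu_a$ commutes with $\xi$ and each $\mu_{a,i}$ is determined by its first column.

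Pairing with the vector fields of Lemma~\ref{l:vf} gives
\[
(\xi_t+x_a)P_t-P_t\xi'_s=g_te_1e_{d_s}^*,\qquad (\xi'_s-x_a)P_s-P_s\xi_t=g_se_1e_{d_t}^* .
\]
Apply these to $e_1,e_2,\dots$ in turn. They express $P_t$ and $P_s$ in terms of $\xi$ and $x_a$, and they give
\begin{equation}\label{e:gQ}
g_t=Q_s(\xi_t+x_a),\qquad g_s=Q_t(\xi_s-x_a).
\end{equation}
Also $u_i=1$ for $i\ne s,t$. These formulas determine $g$, $u$ and $u'$. So $\Lambda_0$ is a closed subscheme of the irreducible variety of all $((Q_i),x_a)$ for which the weights of $a$ are nonzero.

Since $\Lambda$ is defined by $\dim Y_a$ equations, every component of $\Lambda_0$ has at least the dimension of that variety. So the two are equal if $\Lambda$ is nonempty. To find a point, let $\mathsf c\in GL_e$ be the companion matrix of $u^e-1$, and let $\mathsf n$ be that of $u^d$. At $g=\mathsf c^d$, $u=u'=1$ we have
\[
\tr(\mathsf c\,dg\,g^{-1})-\tr(\mathsf n\,dg^\flat(g^\flat)^{-1})
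=\sum_{c=1}^{e-d+1}dg_{c+d-1,c}+\chi(dB)-\chi(du+dB+du')=d\mathsf w .
\]
This gives a point of $\Lambda$ with $x_a=0$, for either orientation of the arrow.

Now take all arrows. A point of $\Xt$ is critical with multiplier $\xi$ exactly when $(y_a,\gamma_{a-1}^{-1}\xi\gamma_{a-1})$ lies in the scheme $\Lambda$ for each $a$. A unique element of $U^n$ puts these $n$ conjugates of $\xi$ in companion form. Then \eqref{e:gQ} turns the equation $\mu=\bar q$ into $\lambda_i(\xi_i)=\bar q_i$, which is \eqref{e:bethe}.
\end{proof}

\section{Outline of the proof, and a presentation of the $A$-model}\label{s:outline}

We compare both sides of Theorem~\ref{t:main} with the graded $\RR$-module
\[
\cA=\big(\Gamma'\otimes\OO(\QQ)\big)\Big/\sum_\nu\Pi\big((T^\nu-\bar q^\nu)(\widehat\Gamma'\otimes\OO(\QQ))\big).
\]
In this section we show that $\cA\cong H_{A,0}$ and $\cA/z\cA\cong\Jac$. In Sections~\ref{s:whit} to~\ref{s:prod} we set $z=1$ and compute direct images of $D$-modules. Each arrow contributes its own factor of $\Gamma$, multiplication in $G$ tensors these factors together, and restriction to the centre imposes the relations of $\cA$. This gives a surjection $\cA[z^{-1}]\to G^W$. In Section~\ref{s:end} we reduce modulo $z$ to see that it identifies $\cA$ with $G^W_0$.

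Let $Z_i=Z[\sigma_{i,1}]\cong Z[u]/Q_i(u)$, and let $\co_i:Z_i\to Z$ take the coefficient of $\sigma_{i,1}^{d_i-1}$ in the basis of powers. Write $T_i$ for the shift \eqref{e:shift} by the basis vector $\varepsilon_{i,1}$. It preserves $Z_i\otimes_Z\Gamma\subset\widehat\Gamma$. Up to sign, $\Pi$ is the composite of $\co_i$ with the analogous antisymmetrisation over the stabiliser of $\sigma_{i,1}$. The latter commutes with $T_i$ and maps onto $Z_i\otimes_Z\Gamma$. The $\mathfrak S$-conjugates of the $\varepsilon_{i,1}$ generate the lattice. Therefore the relations of $\cA$ are spanned by
\begin{equation}\label{e:rel}
\co_i(T_iF)-\bar q_i\co_i(F),\qquad i\in I,\quad F\in(Z_i\otimes_Z\Gamma)'.
\end{equation}

\begin{prop}\label{p:pres}
The map $\kappa_q$ induces an isomorphism $\cA\to H_{A,0}$, and
\begin{equation}\label{e:Aconn}
\kappa_q(\sigma_\eta f)=(z\,{}^A\nabla_\eta+\partial_\eta c)\,\kappa_q(f)\qquad\text{for }f\in Z'[x,z].
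\end{equation}
Moreover $\cA/z\cA\cong\Jac$, by the map $f\mapsto f(\xi)$.
\end{prop}

\begin{proof}
By \eqref{e:clear}, polynomials span $\cA$. We use the presentation of \cite[Theorems 5.1 and 8.1]{FR}. It says that $Z'\to H^*(X)$ is onto, with kernel spanned by the values at $x=0$ of the elements $\Pi(p\prod_{\langle w,\nu\rangle<0}w)$. Here $p\in\C[\sigma]'$, and $\nu$ has entries $0$ and $1$ with $\theta(\nu)<0$. In $\cA$ we have
\[
\Pi\Big(p\prod_{\langle w,\nu\rangle<0}w\Big)=\bar q^{-\nu}\,\Pi\Big(p(\sigma-z\nu)\prod_{\langle w,\nu\rangle>0}w\Big),
\]
and the right side has smaller degree in $\sigma$. By induction on this degree, $\cA$ is generated over $\RR$ by homogeneous lifts $f_j\in Z'$ of a basis of $H^*(X)$.

By \eqref{e:Ishift} the map $f\mapsto\mathcal I(\Delta f)$ kills the relations of $\cA$. By \eqref{e:IS}, $\kappa_q$ is therefore well defined on $\cA$. The $\kappa_q(f_j)$ form a basis of $H_{A,0}$, since they differ from the $\kappa(f_j)$ by a matrix which is unitriangular for the degree. So $\kappa_q$ is an isomorphism. Equation \eqref{e:Aconn} follows from $\mathcal I(\sigma_\eta F)=(z\partial_\eta+\sigma_\eta)\mathcal I(F)$.

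Finally, $\Gamma'/z\Gamma'=Z'[x][(\prod w)^{-1}]$, and modulo $z$ the operator $T_i$ is multiplication by $\lambda_i(\sigma_{i,1})$. The pairing $\co_i(FF')$ on $Z_i$ is perfect. So the relations \eqref{e:rel} become the equations \eqref{e:bethe}.
\end{proof}

\section{Whittaker modules and shift operators}\label{s:whit}

From here until Section~\ref{s:end} we set $z=1$, also in $\Gamma$. We use the following theorem of Kostant and Skryabin.

\begin{thm}[\cite{Ko,GG}]\label{t:KS}
Consider modules $M$ over a reductive Lie algebra $\fg$ on which $y-\chi(y)$ is locally nilpotent for all $y\in\fu$. Let $\Wh(M)$ be the common kernel of these operators. Then $\Wh$ is an equivalence onto the category of modules over the centre of $U\fg$. Its inverse is the tensor product with $\mathsf Q_\chi=U\fg\otimes_{U\fu}\C_\chi$. Moreover $H^j(\fu,M\otimes\C_{-\chi})=0$ for $j>0$.
\end{thm}

By Poincar\'e duality, $H_j(\fu,M\otimes\C_{-\chi})$ is $\Wh(M)$ for $j=\ell$ and is zero otherwise.

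Let $D$ be the ring of differential operators on $G$. Fix a vertex $i$. In this section $d=d_i$, $V=\C^d$, and $g$ is the matrix of coordinates on $GL_d$. The invariant vector fields form matrices
\[
\sL_{bc}=\sum_rg_{br}\frac{\partial}{\partial g_{cr}},\qquad \sR_{bc}=\sum_rg_{rc}\frac{\partial}{\partial g_{rb}} .
\]
They act on columns by $(\sL F)_b=\sum_c\sL_{bc}F_c$ and on rows by $(\sL F)_c=\sum_b\sL_{bc}F_b$, and likewise for $\sR$. We identify $Z$ with the bi-invariant operators, so that $\sigma_{i,b}=\lambda_b+d-b$ on the matrix coefficients of the irreducible representation $V_\lambda$. Then
\begin{equation}\label{e:trL}
\tr\sL=\sum_b\sigma_{i,b}-\binom d2 .
\end{equation}

On functions with values in $V^{\otimes k}$, a superscript $(j)$ indicates the $j$th factor, and $s_{lj}$ exchanges two factors. Put
\[
y_j=\sL^{(j)}-\sum_{l<j}s_{lj},\qquad y'_j=\sR^{(j)}+d+\sum_{l>j}s_{jl}.
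\]
The $y_j$ commute and satisfy $s_{j,j+1}y_js_{j,j+1}=y_{j+1}+s_{j,j+1}$ \cite{AS}. So a polynomial in the $y$'s which is symmetric in $y_j,y_{j+1}$ commutes with $s_{j,j+1}$. The Leibniz rule gives
\begin{equation}\label{e:leib}
y_j\,g^{(1)}\cdots g^{(j-1)}=g^{(1)}\cdots g^{(j-1)}\sL^{(j)},\qquad y_j\,g^{\otimes k}=g^{\otimes k}y'_j .
\end{equation}
Let $\Alt:V^{\otimes d}\to\C$ be the determinant.

\begin{lem}\label{l:CH}
The following identities of differential operators hold.
\begin{enumerate}
\item[(a)] On columns, $Q_i(\sL)=Q_i(\sR+d-1)=0$. On rows, $Q_i(\sR)=Q_i(\sL+d-1)=0$.
\item[(b)] For $f\in Z_i$, define operators $f^{\sL}$ and $f^{\sR}$ on columns by substituting $\sL$ and $\sR+d-1$ for $\sigma_{i,1}$. Then $g\,f^{\sR}=f(\sigma-\varepsilon_{i,1})^{\sL}\,g$.
\item[(c)] $\Alt\circ f(y_1,\dots,y_d)=f(\sigma_{i,1},\dots,\sigma_{i,d})\circ\Alt$ for symmetric $f$.
\end{enumerate}
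\end{lem}

\begin{proof}
It suffices to check these on the matrix coefficients of each $V_\lambda$. On columns, $\sR$ is the Casimir tensor of $V\otimes V_\lambda$, and it acts on the summand $V_{\lambda+\varepsilon_b}$ by $\lambda_b+1-b$. Similarly $\sL$ is minus the Casimir tensor of $V\otimes V_\lambda^*$, and it acts on $V^*_{\lambda-\varepsilon_b}$ by $\lambda_b+d-b$. On rows these eigenvalues are interchanged. This proves (a).

Multiplication by $g$ sends a column in the summand $V_{\lambda+\varepsilon_b}$ to a column of matrix coefficients of $V_{\lambda+\varepsilon_b}$. Together with $\sL g=g(\sR+d)$ this proves (b).

The joint eigenspaces of the $y_j$ on $V^{\otimes d}\otimes V_\lambda^*$ correspond to the ways of subtracting $\varepsilon_{b_1},\dots,\varepsilon_{b_d}$ from $\lambda$ in turn. The map $\Alt$ kills those for which the $b_j$ are not distinct. On the others $y_j=\sigma_{i,b_j}$. This proves (c).
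\end{proof}

A $D$-module $\MM$ is a module over $\fg\oplus\fg$ through left and right translations. Call $\MM$ \emph{bi-Whittaker} if Theorem~\ref{t:KS} applies to it for the character modelled on functions with $m(vgv')=e^{\chi(v)+\chi(v')}m(g)$. Let $K(\MM)$ be its $Z$-module of Whittaker vectors. We can tensor $\MM$ with $V^{\otimes k}$ for either copy of $\fg$. We call the resulting Whittaker vectors \emph{left vectors} and \emph{right vectors}. Infinitesimally they satisfy, respectively,
\[
F(vgv')=e^{\chi(v)+\chi(v')}\,vF(g),\qquad F(vgv')=e^{\chi(v)+\chi(v')}\,v'^{-1}F(g).
\]
For $m\in K(\MM)$, the vector $e_1^{\otimes k}m$ is of both kinds. The $y_j$ preserve left vectors and the $y'_j$ preserve right vectors. Multiplication by $g^{\otimes k}$ is a bijection from right vectors to left vectors.

Let $F$ be a left vector whose components $F_{\mathbf b}$ vanish for $|\mathbf b|=b_1+\dots+b_k>r$. For $b>c$ we have $\sL_{bc}F=\delta_{b,c+1}F+E_{cb}F$, where the matrix unit $E_{cb}$ acts on $V^{\otimes k}$. It follows that
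\begin{equation}\label{e:tri}
(y_jF)_{\mathbf b}=F_{\mathbf b-\varepsilon_j}\qquad\text{for }|\mathbf b|>r .
\end{equation}
The same holds for right vectors and $y'_j$. It also holds for rows, with the order of the indices reversed.

For $k=1$, the last nonzero component of a left or right vector lies in $K(\MM)$. By \eqref{e:tri}, the maps $f\otimes m\mapsto f^{\sL}e_1m$ and $f\otimes m\mapsto f^{\sR}e_1m$ therefore identify $Z_i\otimes_ZK(\MM)$ with the left and the right vectors. In both cases $\co_i$ becomes the last component.

\begin{defn}
The \emph{shift operator} $T_i$ is the bijection of $Z_i\otimes_ZK(\MM)$ given by multiplication by $g$, from right vectors to left vectors.
\end{defn}

By Lemma~\ref{l:CH}(b) we have $T_if=f(\sigma-\varepsilon_{i,1})T_i$ for $f\in Z_i$, just as on $Z_i\otimes_Z\Gamma$.

\begin{lem}\label{l:alt}
Let $m\in K(\MM)$.
\begin{enumerate}
\item[(a)] For polynomials $f_1,\dots,f_d$ in one variable,
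\[
\Alt\big(f_1(y_1)\cdots f_d(y_d)\,e_1^{\otimes d}m\big)=\frac{\det(f_r(\sigma_{i,b}))}{\det(\sigma_{i,b}^{\,r-1})}\,m .
\]
\item[(b)] Suppose that $ge_1m=f(\sL)e_1m$, where the coefficients of $f$ are polynomials in $x$ and in the bi-invariant operators at the other vertices. Then
\[
(ge_1)^{\otimes k}m=f(y_1)\cdots f(y_k)\,e_1^{\otimes k}m,\qquad (\det g)\,m=\prod_bf(\sigma_{i,b})\,m .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) The map $p\mapsto\Alt(p(y)e_1^{\otimes d}m)$ kills the polynomials which are symmetric in some pair $y_j,y_{j+1}$. So it factors through antisymmetrisation. By Lemma~\ref{l:CH}(c) it is linear over symmetric polynomials. By \eqref{e:tri} it sends $p_0=y_2y_3^2\cdots y_d^{d-1}$ to $m$. These properties determine it.

(b) The first formula follows by induction on $k$ from the first identity in \eqref{e:leib}. For the second, \eqref{e:tri} gives $m=\Alt(p_0(y')e_1^{\otimes d}m)$. Hence
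\[
(\det g)\,m=\Alt\big(g^{\otimes d}p_0(y')e_1^{\otimes d}m\big)=\Alt\big(p_0(y)(ge_1)^{\otimes d}m\big),
\]
and (a) applies.
\end{proof}

\section{The $D$-module of an arrow}\label{s:arrow}

Let $Y$ be one of the $Y_a$, or a product of consecutive ones. It has a map $\mu$ to $G$, a potential $\Weq_Y=\sum\Weq_a$, and its own parameters $x_a$. The direct image of its exponential $D$-module is the complex
\begin{gather*}
C(Y)=D\otimes_{\OO(G)}\Omega^\bullet(Y)[x],\\
\mathsf d(\Theta\otimes\alpha)=\Theta\otimes(d\alpha+d\Weq_Y\wedge\alpha)-\sum_{i,b,c}\Theta\,\sL_{i,bc}\otimes(d\mu\,\mu^{-1})_{i,cb}\wedge\alpha ,
\end{gather*}
with top forms in degree $0$. At any vertex the last term can equally be written with $\sR$ and $\mu^{-1}d\mu$.

The group $U\times U$ acts on $C(Y)$. For $y\in\fu\oplus\fu$ let $i_y$ denote contraction. Cartan's formula reads
\begin{equation}\label{e:cartan}
\mathsf d\,i_y+i_y\,\mathsf d=(\text{derivative of the group action})-(y-\chi(y)),
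\end{equation}
where the last $y$ acts through $D$. So the cohomology modules of $C(Y)$ are bi-Whittaker.

Let $\MM_a=H^0C(Y_a)$, and write $[\varphi]$ for the class of $1\otimes\varphi\,\omega_a$. Then $m_a=[1]$ lies in $K(\MM_a)$. Define $\Gamma_a$ and its shifts like $\Gamma$, using only $x_a$ and the weights of $a$.

\begin{lem}\label{l:eigen}
We have $\mu_{a,i}e_1m_a=e_1m_a$ for $i\ne s,t$, and
\[
g_te_1m_a=Q_s(\sL_t+x_a)\,e_1m_a,\qquad g_se_1m_a=Q_t(\sR_s+d_s-1-x_a)\,e_1m_a .
\]
\end{lem}

\begin{proof}
The first statement is clear. For $\sv$ as in Lemma~\ref{l:vf}, the element $\mathsf d(1\otimes i_\sv\omega_a)$ vanishes in $\MM_a$. Note that left translation of $g_s$ is inverse right translation of $\mu_{a,s}$. Letting $H$ vary, we obtain the matrix identity
\[
(\mathsf a-\mathsf b)[P_i]=g_ie_1e^*_{d_j}\,m_a,
\]
where $\mathsf a$ acts on each column, $\mathsf b$ acts on each row, and
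\[
(\mathsf a,\mathsf b)=\begin{cases}(\sL_t+x_a,\ \sR_s)&\text{if }i=t,\\ (\sR_s+d_s-1-x_a,\ \sL_t+d_t-1)&\text{if }i=s.\end{cases}
\]
The operators $\mathsf a$ and $\mathsf b$ commute, and $Q_j(\mathsf b)=0$ by Lemma~\ref{l:CH}(a). Therefore
\[
Q_j(\mathsf a)[P_i]=\frac{Q_j(\mathsf a)-Q_j(\mathsf b)}{\mathsf a-\mathsf b}\,\big(g_ie_1e^*_{d_j}m_a\big).
\]
Take the first column. On the left we get $Q_j(\mathsf a)e_1m_a$, because $P_ie_1=e_1$. On the right, by \eqref{e:tri} for rows, only the term $\mathsf b^{d_j-1}$ contributes, and it gives $g_ie_1m_a$.
\end{proof}

\begin{prop}\label{p:arrow}
There is a $Z[x_a]$-linear surjection $\Gamma_a\to K(\MM_a)$ which sends $1$ to $m_a$ and commutes with all the $T_i$.
\end{prop}

\begin{proof}
Let $\mathsf T$ be the shift of $\Gamma_a$ by $\sum_b\varepsilon_{t,b}$. Then $\Gamma_a=\bigcup_r\mathsf T^{-r}Z[x_a]$. Multiplication by $\det g_t$ shifts the variables $\sigma$ in the same way as $\mathsf T$, and it commutes with the $T_i$. By Lemmas~\ref{l:eigen} and~\ref{l:alt}(b) we have $(\det g_t)m_a=(\mathsf T1)m_a$. So
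\[
\mathsf T^{-r}f\longmapsto(\det g_t)^{-r}fm_a
\]
is a well-defined linear map. Lemma~\ref{l:eigen} says that it commutes with $T_s^{-1}$, and with $T_i$ for $i\ne s$, on the element $1$. By semilinearity it does so everywhere. As the shifts are bijective, it commutes with all $T_i^{\pm1}$.

Let $K'$ be the image, and let $\MM'$ be the $(\fg\oplus\fg)$-submodule which it generates. By Theorem~\ref{t:KS} we have $K(\MM')=K'$. The same theorem shows that $\C^{d_i}\otimes\MM'$, with either of its two module structures, is generated by $Z_i\otimes_ZK'$. Multiplication by the $i$th coordinate matrix intertwines the two structures on $\C^{d_i}\otimes\MM_a$, and $T_i^{\pm1}$ preserves $Z_i\otimes_Z K'$. So $\MM'$ is stable under the entries of this matrix and of its inverse. Hence $\MM'$ is a $D[x_a]$-submodule containing $m_a$.

It remains to show that $m_a$ generates $\MM_a$ over $D[x_a]$. At a vertex $i\ne s,t$ we have the direct image under the closed embedding of $U_{d_i}$, which is cyclic. So we may ignore these vertices. Since $g^\flat:Y_a\to GL_d$ is smooth, the direct image is also computed by the complex $U\mathfrak{gl}_e\otimes\Omega^\bullet(Y_a/GL_d)[x_a]$. Its terms are acyclic for $U_d\times U_d$, because $Y_a\to S$ is a trivial torsor. Its cohomology modules are acyclic by Theorem~\ref{t:KS}. Hence every $(U_d\times U_d)$-invariant class in $\MM_a$ has an invariant representative, that is, one in $U\mathfrak{gl}_e\otimes\OO(S)[x_a]\omega_a$. As $S$ is closed in $GL_e$, these classes lie in $D[x_a]m_a$. They generate $\MM_a$ by Theorem~\ref{t:KS}.
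\end{proof}

\section{Products and restriction to the centre}\label{s:prod}

\subsection{Products}
Fix a generator $\Upsilon$ of $\bigwedge^\ell\fu$. Let $Y'\times Y''$ be a product of consecutive factors of $\YY$. Suppose that $C(Y')$ and $C(Y'')$ have no cohomology above degrees $-r'$ and $-r''$, and let $\MM'$ and $\MM''$ be their cohomology in these degrees. Let $\fg$ act on $\MM'\otimes\MM''$ by $\sR'-\sL''$, that is, along the fibres of $(g',g'')\mapsto g'g''$. The group $U$ acts correspondingly on $Y'\times Y''$.

\begin{lem}\label{l:conv}
The complex $C(Y'\times Y'')$ has no cohomology above degree $-r'-r''-\ell$. Let $\MM$ be its cohomology in that degree. There is a map $\langle\,\cdot\,\rangle:(\MM'\otimes\MM'')^{\fu}\to\MM$ with the following properties.
\begin{enumerate}
\item[(a)] It induces an isomorphism $K(\MM')\otimes_ZK(\MM'')\to K(\MM)$.
\item[(b)] It sends the class of a $U$-invariant cycle $1\otimes\alpha$ to the class of $1\otimes i_\Upsilon\alpha$.
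\item[(c)] Fix a vertex. For $m'\in K(\MM')$ and a left vector $F\in V^{\otimes k}\otimes\MM''$,
\[
y_j\langle g'^{\otimes k}m'\otimes F\rangle=\langle g'^{\otimes k}m'\otimes y_jF\rangle .
\]
\item[(d)] Under \textup{(a)}, the shift $T_i$ of $\MM$ is the tensor product over $Z_i$ of the shifts of $\MM'$ and $\MM''$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $C(Y'\times Y'')=C(Y')\otimes_{U\fg}C(Y'')$, and the factors are free over $U\fg$. So this complex computes the homology of $\fg$ with coefficients in $C(Y')\otimes C(Y'')$.

For bi-Whittaker modules $M',M''$, resolve $M''$ as a $\fg$-module by sums of copies of $\mathsf Q_\chi$. The homology $H_*(\fg,M'\otimes\mathsf Q_\chi)$ is the twisted $\fu$-homology of $M'$, so it is $\Wh(M')$ in degree $\ell$. Hence $H_j(\fg,M'\otimes M'')$ vanishes for $j<\ell$, and equals $\Wh(M')\otimes_Z\Wh(M'')$ for $j=\ell$. This gives the vanishing, and $\MM=H_\ell(\fg,\MM'\otimes\MM'')$.

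Define $\langle m\rangle$ to be the class of the Chevalley--Eilenberg cycle $\pm\Upsilon\otimes m$. Taking Whittaker vectors for the two outer actions gives (a). By \eqref{e:cartan}, the iterated contractions of $\alpha$ define a chain map from the standard resolution of the trivial $\fu$-module to $C(Y')\otimes C(Y'')$. Evaluating it on $\Upsilon$ gives (b), for a choice of sign depending only on the degrees.

By \eqref{e:leib} and the Leibniz rule, the two sides of (c) differ by
\[
\Big\langle\sum_{b,c}(\sR'_{bc}-\sL''_{bc})\big(g'^{\otimes k}E_{bc}^{(j)}\,m'\otimes F\big)\Big\rangle .
\]
Up to sign, the argument is the boundary of the $\fu$-invariant $1$-chain
\[
\beta=\sum_{b,c}E_{cb}\otimes g'^{\otimes k}E^{(j)}_{bc}\,m'\otimes F .
\]
Since $\fu$ is nilpotent, $\partial(\Upsilon\wedge\beta)=\pm\Upsilon\wedge\partial\beta$. So the difference is zero.

Finally, write $g'e_1m'=\sum\sL^re_1m'_r$ and $g''e_1m''=\sum\sL^le_1m''_l$. By (c) with $k=1$,
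\[
g'g''e_1\langle m'\otimes m''\rangle=\sum_l\sL^l\langle g'e_1m'\otimes m''_l\rangle=\sum_{r,l}\sL^{r+l}e_1\langle m'_r\otimes m''_l\rangle .
\]
This is (d).
\end{proof}

Multiplication identifies $\Gamma$ with the tensor product of the $\Gamma_a$ over $Z$, compatibly with the shifts. Let $\omega'$ be $\omega_1\wedge\dots\wedge\omega_n$ contracted along the $n-1$ copies of $U$ which lie between consecutive factors.

\begin{cor}\label{c:total}
The complex $C(\YY)$ has no cohomology above degree $-(n-1)\ell$. Let $\MM$ be its cohomology in that degree, and let $m\in\MM$ be the class of $\omega'$.
\begin{enumerate}
\item[(a)] There is a $Z[x]$-linear surjection $\Gamma\to K(\MM)$, written $f\mapsto fm$, which commutes with all the $T_i$.
\item[(b)] In the situation of Theorem~\ref{t:pluck}, the form $p_{i,J}\,\omega'$ represents $s_{i,J}\,m$.
\end{enumerate}
\end{cor}

\begin{proof}
All but (b) follows from Proposition~\ref{p:arrow} and Lemma~\ref{l:conv}. For (b), let $a_1\ge\dots\ge a_k$ be indices such that no arrow $a<a_1$ starts at $i$. We claim that
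\[
\mathbf v_{a_1}\otimes\dots\otimes\mathbf v_{a_k}\,\omega'\quad\text{represents}\quad\pi_{a_1}(y_1)\cdots\pi_{a_k}(y_k)\,e_1^{\otimes k}m .
\]
Final factors with $a_j=1$ only tensor both sides with $e_1$, so assume $a_k\ge2$. For $n=1$ the claim is Lemma~\ref{l:alt}(b), which applies by Lemma~\ref{l:eigen}.

For $n>1$ write $\YY=Y_1\times Y''$, and let $F$ be the corresponding class for $Y''$. By Lemma~\ref{l:conv}(b) our form represents $\langle g'^{\otimes k}m_1\otimes F\rangle$. Insert the formula for $F$ given by induction, and move its polynomial in the $y_j$ outside by Lemma~\ref{l:conv}(c). Then apply the case $n=1$ to $(g'e_1)^{\otimes k}m_1$. This proves the claim. Now take $k=d_i$ and apply Lemma~\ref{l:alt}(a).
\end{proof}

\subsection{Restriction to the centre}
Write $C|_\cZ=\OO(\cZ)\otimes^L_{\OO(G)}C$, and let $\bar q_i$ be the coordinates on $\cZ$.

\begin{lem}\label{l:res}
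The complex $C(\YY)|_\cZ$ has no cohomology above degree $-n\ell$. Let $\mathcal H$ be its cohomology in that degree. There is a $\C[x]$-linear map $\res:K(\MM)\to\mathcal H$ with the following properties.
\begin{enumerate}
\item[(a)] Its image spans $\mathcal H$ over $\OO(\cZ)$.
\item[(b)] $\res(\co_i(T_iF))=\bar q_i\res(\co_iF)$ for $F\in Z_i\otimes_ZK(\MM)$.
\item[(c)] $\res\circ\tr\sL_i=\bar q_i\partial_{\bar q_i}\circ\res$.
\item[(d)] Suppose that $m'$ is represented by a $(U\times U)$-invariant cycle $1\otimes\alpha$, and let $f\in Z$. Then $\res(fm')$ is represented by $f\otimes i_\Upsilon\alpha$, where $U$ acts on $\YY$ by $y\mapsto vyv^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal P=D\otimes\bigwedge^\bullet(\fu\oplus\fu)$ be the Chevalley--Eilenberg complex for right multiplication by the operators $y-\chi(y)$. It is a complex of free $D$-modules in degrees $\le0$. Its cohomology is bi-Whittaker, by Cartan's formula.

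On $\cZ$ the left and right invariant vector fields agree. So $\mathcal P|_\cZ$ is $\OO(\cZ)\otimes U\fg\otimes\bigwedge^\bullet(\fu\oplus\fu)$, with the two copies of $\fu$ acting on the two sides of $U\fg$. It computes the twisted $\fu$-homology of $\OO(\cZ)\otimes\mathsf Q_\chi$, which is $\OO(\cZ)\otimes Z$ in degree $-\ell$. The element $f\in Z$ is represented by $f\otimes\Upsilon$, with $\Upsilon$ taken in the copy of $\fu$ which acts by conjugation.

Let $C$ be any complex with bi-Whittaker cohomology in degrees $\le0$. By Theorem~\ref{t:KS}, morphisms $\mathcal P\to C$ in the derived category correspond bijectively to elements $m'\in K(H^0C)$. Define $\res(m')\in H^{-\ell}(C|_\cZ)$ to be the image of $1\otimes\Upsilon$. The sum of all these morphisms is onto $H^0C$, so its cone is a complex of the same kind in degrees $\le-1$. By induction on $r\le\ell$, the restriction of every such $C$ lies in degrees $\le-r$. It follows that $H^{-\ell}(C|_\cZ)$ is spanned by the images of the classes $f\otimes\Upsilon$.

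If $\Theta\in D$ is invariant under $U\times U$, then right multiplication by $\Theta$ is an endomorphism of $\mathcal P$. So $\res(\Theta m')$ is the image of $\Theta|_\cZ\otimes\Upsilon$ under the morphism $m'$. Taking $\Theta\in Z$ gives (a), and taking $\Theta=\tr\sL_i$ gives (c). For (b) with $F=\sigma_{i,1}^r\otimes m'$, take the invariant operators
\[
e_d^*\,g\,(\sR+d-1)^re_1\qquad\text{and}\qquad e_d^*(\sR+d-1)^re_1
\]
at the vertex $i$. They send $m'$ to $\co_i(T_iF)$ and $\co_i(F)$, and their restrictions to $\cZ$ differ by the factor $\bar q_i$.

We apply this to a shift of $C(\YY)$. By Proposition~\ref{p:smooth}, $\mu$ is transversal to $\cZ$, so the restriction of this complex is computed term by term. In the situation of (d), the morphism $\mathcal P\to C$ is given by the iterated contractions of $\alpha$, by \eqref{e:cartan}. This gives (d), after a choice of overall sign.
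\end{proof}

\section{Completion of the proofs of Theorems~\ref{t:main} and~\ref{t:pluck}}\label{s:end}

We restore the variable $z$. Write $\mathbb H^j$ for the hypercohomology groups of the twisted de Rham complex of $\Xc$, so that $G^W_0=\mathbb H^N$.

\begin{lem}\label{l:torsion}
Multiplication by $z$ is injective on $\mathbb H^j$ for $j\ne N+1$, and there is an exact sequence
\[
0\to G_0^W/zG_0^W\to\Jac\cdot\omega\to\ker(z:\mathbb H^{N+1}\to\mathbb H^{N+1})\to0 .
\]
\end{lem}

\begin{proof}
By Proposition~\ref{p:pres}, the critical scheme is finite over $\QQ\times\C^n_x$, so it has codimension $N$. Modulo $z$ the twisted de Rham complex is the Koszul complex of $d\Weq$, which is therefore a resolution. So its hypercohomology is $\Jac\cdot\omega$, in degree $N$. Now use the long exact sequence for multiplication by $z$.
\end{proof}

Define $C'_z$ like $C(\YY)$, but for the map to $G'$. In it we replace $d$ by $zd$, and $D$ by the ring generated over $\OO(G')[z]$ by $z$ times the vector fields. The bi-invariant operators now form the graded ring $Z'[z]$. Put
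\[
\mathcal B=\OO(\QQ)\otimes_{\OO(G')}C'_z,\qquad \mathcal H'=H^{-n\ell}(\mathcal B|_{z=1}).
\]
Let $\mathsf t=\sum_i\tr\sL_i$ and $\fg'=\operatorname{Lie}G'$. Then $U\fg=\C[\mathsf t]\otimes U\fg'$, and the ideal of $\cZ$ is generated by functions which commute with $\mathsf t$. Hence
\begin{equation}\label{e:kash}
C(\YY)|_\cZ=\bigoplus_{r\ge0}\mathsf t^r\,\mathcal B|_{z=1},\qquad \mathcal H=\bigoplus_{r\ge0}\mathsf t^r\,\mathcal H' .
\end{equation}

\begin{lem}\label{l:lattice}
We have $G^W/(z-1)G^W=\mathcal H'$, and $\mathbb H^j[z^{-1}]=0$ for $j>N$. There is a graded $\C[x,z]$-linear map $\Psi:Z'[x,z]\to G^W_0$ with $\Psi(1)=[\omega]$, such that
\[
\Psi(f)|_{z=1}=q^\varrho\res(fm),\qquad \Psi(f)|_{z=0}=f(\xi)\,\omega\in\Jac\cdot\omega .
\]
\end{lem}

\begin{proof}
Regard $\mathcal B$ as a complex of sheaves on the affine variety $\YY$, supported on $\Xt$. Filter it by the order of the operator minus the degree of the form. The associated graded complex is $\operatorname{Sym}\fg'\otimes\Omega^\bullet_\YY|_{\Xt}[x,z]$, with the Koszul differential of $d\mu$. Since $\mu$ is a submersion along $\Xt$, the map
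\[
\alpha\longmapsto1\otimes\mu^*\omega_{G'}\wedge\tilde\alpha,
\]
where $\tilde\alpha$ is any local extension of $\alpha$, is a quasi-isomorphism from the twisted de Rham complex of $\Xt/\QQ$ to $\mathcal B$. It takes degree $N$ to degree $-n\ell$. This is the usual base change map, and it respects the connection on $\QQ$ for the potential $\sum\Weq_a$.

At $z=1$, pullback along the affine space bundle $\Xt\to\Xc$ is an isomorphism on twisted de Rham cohomology. A graded $\C[z^{\pm1}]$-module is determined by its fibre at $z=1$. With \eqref{e:kash} and Lemma~\ref{l:res}, this gives the first sentence.

Now take the subcomplex of $\mathcal B$ of sections which are $U^n$-invariant and killed by contraction with $\operatorname{Lie}U^n$. It is a complex of sheaves on $\Xc$. Since $\Xt\to\Xc$ is a torsor, taking invariants is exact on each step of the filtration. The graded complex is again a Koszul complex, with the forms on $\YY$ replaced by the horizontal ones. So the same map is a quasi-isomorphism from the twisted de Rham complex of $\Xc/\QQ$ to this subcomplex, without inverting $z$.

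For $f\in Z'[x,z]$, the section $q^\varrho f\otimes i_\Upsilon\omega'$ lies in the top degree of the subcomplex, so it is a cycle. Let $\Psi(f)$ be its class. We normalise the Haar form and the polyvector in the definition of $\omega$ so that $\Psi(1)=[\omega]$. The map is graded, because $\omega$ has degree $0$ and $\C^*$ acts on $G'$ by two-sided translations. Its value at $z=1$ is given by Lemma~\ref{l:res}(d).

At $z=0$ the subcomplex is the Koszul complex of $\sum d\Weq_a-\tr(\xi\,d\mu\,\mu^{-1})$ on $(\Xt\times\fg'^*)/U^n$, and $f$ becomes its symbol $f(\xi)$. This gives the last formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Extend $\Psi$ to a graded map $\Gamma'\otimes\OO(\QQ)\to G^W$ by the formula $\Psi(f)|_{z=1}=q^\varrho\res(fm)$. By Corollary~\ref{c:total}(a) and Lemma~\ref{l:res}(b), the right side kills the relations \eqref{e:rel}. By \eqref{e:clear} it therefore lies in $\mathcal H'$, so the extension makes sense and factors through $\cA$.

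We have $\Gamma=\bigoplus\mathsf t^r\Gamma'$ and $\res(\mathsf t^rfm)=\mathsf t^r\res(fm)$. Also $\OO(\cZ)\mathsf t^r\subset\sum_j\mathsf t^j\OO(\cZ)$. So Corollary~\ref{c:total}(a), Lemma~\ref{l:res}(a) and \eqref{e:kash} show that $\res(\Gamma'm)$ spans $\mathcal H'$. Hence $\Psi:\cA[z^{-1}]\to G^W$ is onto.

By Lemma~\ref{l:torsion} we have $G^W_0\subset G^W$. Since polynomials span $\cA$, we have $\Psi(\cA)\subset G^W_0$. By Proposition~\ref{p:pres} and Lemma~\ref{l:lattice}, the composite
\begin{equation}\label{e:modz}
\cA/z\cA\longrightarrow G^W_0/zG^W_0\hookrightarrow\Jac\cdot\omega
\end{equation}
is bijective. An element of $\ker\Psi$ is therefore divisible by every power of $z$. As $\cA$ is free over $\RR$, it is zero.

Given $b\in G^W_0$, choose $r\ge0$ minimal with $z^rb=\Psi(f)$ for some $f\in\cA$. If $r>0$, then $f\in z\cA$ by \eqref{e:modz}, which contradicts minimality. So $\Psi:\cA\to G^W_0$ is an isomorphism. Put $\Phi=\Psi\circ\kappa_q^{-1}$.

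By \eqref{e:trL} and Lemma~\ref{l:res}(c), and the choice of the factor $q^\varrho$, the connection for $\sum\Weq_a$ satisfies $z\nabla_\eta\Psi(f)=\Psi(\sigma_\eta f)$. For the potential $\Weq$ this reads
\[
\Psi(\sigma_\eta f)=(z\,{}^B\nabla_\eta+\partial_\eta c)\,\Psi(f).
\]
Comparison with \eqref{e:Aconn} shows that $\Phi$ commutes with $\nabla_\eta$. As $\Phi$ is graded, it commutes with $\nabla_{\mathcal E}$ by \eqref{e:euler}.

Finally, \eqref{e:modz} and Lemma~\ref{l:torsion} show that $z$ is injective on every $\mathbb H^j$. So $\mathbb H^j=0$ for $j>N$, by Lemma~\ref{l:lattice}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pluck}]
The classes $\Psi(s_{i,J})$ and $[p_{i,J}\,\omega]$ are homogeneous of the same degree $\sum_r\deg\pi_{a_r}-\binom{d_i}2$. They agree at $z=1$, by Corollary~\ref{c:total}(b) and Lemma~\ref{l:res}(d). Hence they agree in $G^W$, and so in $G^W_0$.
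\end{proof}

\end{document}
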